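\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{remark}{Remark}
\newcommand{\theoremname}{}
\newtheorem*{namedtheorem}{\theoremname}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\numberwithin{equation}{section}
\newcommand{\fc}{\mathfrak c}\newcommand{\fb}{\mathfrak b}\newcommand{\fs}{\mathfrak s}\newcommand{\fm}{\mathfrak m}
\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\BB}{\mathbf B}
\newcommand{\G}{\mathcal G}\newcommand{\ns}{\mathrm{ns}}\newcommand{\sep}{\mathrm{sep}}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\Stab}{Stab}

\begin{document}
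\title{Frequencies of curves with many self-intersections in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an exact formula, in terms of integer partitions, for the total frequency of multicurves with $K$ self-intersections in a closed surface of genus $g$. We deduce the asymptotics of the frequency of curves with $K=o(g)$ self-intersections. We also prove that, uniformly over all $K$, the proportion of non-separating curves is $\exp(-2K^3/27g^2)+o(1)$, and for fixed $K$ we find the exact rate at which separating curves become rare. This sharpens and extends results of Liu, Rafi, Souto and Trin.
\end{abstract}
\maketitle

\section{Introduction}
This paper describes a typical curve with $K$ self-intersections in a closed orientable surface $X$ of large genus $g$, where $K$ may depend on $g$. Curves are primitive, unoriented and taken up to free homotopy. The \emph{type} of a curve is its orbit under the mapping class group $\Map(X)$.

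By \cite{Mir1,Mir2,RS,book}, the number of curves of type $\gamma$ and hyperbolic length at most $L$ is asymptotic to $\fc_g(\gamma)L^{6g-6}$ times a factor independent of $\gamma$. The number $\fc_g(\gamma)$ is the \emph{frequency} of $\gamma$. We write $\fc_g(\iota=K)$ for the sum of the frequencies of all types of curves with $K$ self-intersections. It splits as $\fc_g(\iota=K,\sep)+\fc_g(\iota=K,\ns)$, according to whether the complement of a minimal representative in general position is disconnected or connected.
\medskip

\noindent\textbf{Separating vs.\ non-separating.}
Delecroix, Goujard, Zograf and Zorich \cite{DGZZ} proved that separating simple curves are exponentially rare as $g\to\infty$. For fixed $K\ge1$, Liu, Rafi, Souto and Trin \cite{LRST} proved that $\fc_g(\iota=K,\sep)/\fc_g(\iota=K,\ns)=O(g^{-1})$. They noted that the exponent cannot be improved beyond $-2$, and left the optimal rate open. We determine the rate and the constant.

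\begin{named}{Theorem \ref{thm:fixed}}
For fixed $K\ge1$, as $g\to\infty$,
\[\frac{\fc_g(\iota=K,\sep)}{\fc_g(\iota=K,\ns)}\sim\frac{K(8K^2-15K+10)}{108\,g^2}.\]
\end{named}

The leading term in $K$ suggests a transition when $K$ is of order $g^{2/3}$. Our main result confirms this, with no restriction on $K$.

\begin{named}{Theorem \ref{thm:threshold}}
As $g\to\infty$, uniformly in $K\ge0$,
\[\frac{\fc_g(\iota=K,\ns)}{\fc_g(\iota=K)}=\exp\Big(-\frac{2K^3}{27g^2}\Big)+o(1).\]
Suppose that $K/g^{2/3}\to t<\infty$, and choose a type with probability proportional to its frequency. With probability tending to $1$, all complementary components but one are triangles, and their number converges in law to a Poisson variable of mean $2t^3/27$.
\end{named}

\noindent\textbf{Total frequency.}
For fixed $K$, the order of magnitude of $\fc_g(\iota=K)$ is found in \cite{LRST}, up to an undetermined constant. Define $p_d(K)$ by
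\[\sum_{K\ge0}p_d(K)q^K=\prod_{i\ge1}(1-q^i)^{-d},\]
so that $p_d(K)$ counts $d$-tuples of partitions of total size $K$.

\begin{named}{Theorem \ref{thm:total}}
If $g\to\infty$ and $K=o(g)$, then
\[\fc_g(\iota=K)\sim p_{6g-6}(K)\cdot\frac{9\sqrt3}{2\pi}\,\frac{g^2}{4^g}\Big(\frac e{3g}\Big)^{4g}.\]
\end{named}

For fixed $K$ the first factor is asymptotic to $(6g)^K/K!$. Partitions enter through the following identity, in which $\fb_g$ is the total frequency of simple multicurves.

\begin{named}{Theorem \ref{thm:exact}}
For all $g\ge3$ and $K\ge0$, the frequencies of the types of multicurves with $K$ self-intersections add up to $p_{6g-6}(K)\,\fb_g$.
\end{named}

The cases $K=1,2$ are due to Erlandsson and Souto \cite{ES}.

\begin{remark}
For $K$ of order $g$ or larger we do not obtain an asymptotic formula for $\fc_g(\iota=K)$. The upper bound given by Theorem \ref{thm:exact}, and Theorem \ref{thm:threshold}, do hold in that range.
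\end{remark}

\noindent\textbf{Extracting asymptotics.}
As in \cite{LRST}, we write frequencies as integrals of Kontsevich polynomials over arc systems and apply Aggarwal's estimates \cite{Agg}. The resulting products of hyperbolic sines appear in \cite{BGL,LRST}. The importance of arcs meeting the curve once is also an observation of \cite{LRST}.

We cut along those arcs, and show that the resulting \emph{blocks} can be reglued freely. Under a random regluing, the probability of obtaining a single curve depends only on the number of cuts. This compares curves with multicurves, which Theorem \ref{thm:exact} counts. The usual switching method of random graph theory then controls the blocks. For $K$ of order $g$ we switch in shear coordinates instead, in the spirit of Kesten's pattern theorem \cite{Kes}.
\medskip

\noindent\textbf{Plan of the paper.}
Section \ref{sec:back} collects background. Theorem \ref{thm:exact} is proved in Section \ref{sec:exact}. Section \ref{sec:blocks} introduces blocks, and Section \ref{sec:asym} proves Theorem \ref{thm:total}. Separating curves are treated in Section \ref{sec:sep}.

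\section{Background}\label{sec:back}
Throughout, $g\ge3$ and $d=6g-6$. The letter $C$ denotes positive constants which may change from line to line, and $(K)_k=K(K-1)\cdots(K-k+1)$.

\subsection{Frequencies}
A \emph{multicurve} is a finite sum $\gamma=\sum m_i\gamma_i$ of distinct curves with positive integer weights. Its self-intersection number $k(\gamma)$ is the minimal number of double points when each $\gamma_i$ is drawn $m_i$ times. A component is \emph{isolated} if it is simple and disjoint from the others. Let $\fm_{\rm Thu}$ be the Thurston measure on $\mathcal{ML}(X)$, normalized by counting integral points. By \cite{book},
\begin{gather}
\fc_g(\gamma)=\fm_{\rm Thu}\big(\{\iota(\cdot,\gamma)\le1\}/\Stab(\gamma)\big)=\frac1{d!}\int_{\mathcal{ML}(X)/\Stab(\gamma)}e^{-\iota(\lambda,\gamma)}\,d\fm_{\rm Thu}(\lambda),\label{eq:freq}\\
L^{-d}\sum_{\gamma'\in\Map(X)\cdot\gamma}\delta_{\gamma'/L}\longrightarrow\frac{\fc_g(\gamma)}{\fb_g}\,\fm_{\rm Thu}\qquad(L\to\infty).\label{eq:equi}
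\end{gather}
The second statement is weak-$*$ convergence on the space of geodesic currents.

\subsection{Kontsevich polynomials}
Let $Z$ be a connected surface of genus $h$ with $n\ge1$ boundary components, and suppose $c=2h-2+n>0$. Its Kontsevich polynomial is
\[V_Z(b)=\sum\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_h\prod_i \frac{b_i^{2d_i}}{2^{d_i}d_i!}.\]
Count the orbits of integral filling arc systems in $Z$ with boundary lengths $b$, weighted by automorphisms. By \cite{Kon,Nor} the result is $0$ if $\sum b_i$ is odd, and is $2^{1-c}V_Z(b)$ up to lower order terms otherwise. Set
\[W_Z(b)=2^{-c}V_Z(b)\prod_i b_i,\qquad A_c=\frac{6^c(c-1)!}{4\pi},\qquad S_N(b)=[u^N]\prod_i2\sinh\frac{b_iu}2,\]
and extend $W_Z$ multiplicatively to disconnected surfaces. For the one-holed torus, $W_Z(b)=b^3/96$.

Write $\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_h=\theta\cdot(6h-5+2n)!!/(24^hh!\prod(2d_i+1)!!)$. Aggarwal \cite[Proposition 1.2, Theorem 1.5, Proposition 4.1]{Agg} proved that $\theta\le(3/2)^{n-1}$, that $\theta\to1$ uniformly as $n/\sqrt h\to0$, and that $\theta\ge1/2$ if $h>30n$ and $h$ is large.

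If all the $\theta$ are replaced by $1$, then $W_Z$ becomes $A_{h,n}S_{3c}$, where $A_{h,n}=2^{2c-n}(6h-5+2n)!!/(24^hh!)$. Now $A_{h-1,n+2}/A_{h,n}=6h/(6h-5+2n)$, and $A_{h,n}\sim A_c$ for $n=1,2$ by Stirling's formula. Hence
\begin{align}
W_Z&\le C^nA_cS_{3c}&&\text{always},\label{eq:W1}\\
W_Z&=(1+o(1))A_cS_{3c}&&\text{if }n=o(\sqrt c),\label{eq:W2}\\
W_Z&\ge C^{-n}A_cS_{3c}&&\text{if }h>30n\text{ and $h$ is large}.\label{eq:W3}
\end{align}
See \cite{GYZ} for finer estimates in a similar normalization.

\begin{lemma}\label{lem:sinh}
Let $N\equiv n \pmod 2$ and $\langle b\rangle=\frac12\sum b_i$. Then
\[\frac2{N!}\Big(\langle b\rangle^N-2\sum_i(\langle b\rangle-b_i/2)^N\Big)\le S_N(b)\le\frac{2\langle b\rangle^N}{N!}.\]
If $N\ge n$ and $\langle b\rangle\ge n/2$, then also $S_N(b)\ge2^{-n}\frac{(\langle b\rangle-n/2)^{N-n}}{(N-n)!}\prod_i\min(1,b_i)$.
\end{lemma}
\begin{proof}
Put $p_i=b_i/(2\langle b\rangle)$. The number $2^{-n}N!S_N/\langle b\rangle^N$ is the probability that a multinomial vector with $N$ trials and probabilities $p_i$ has only odd entries. Reveal the entries in increasing order of $p_i$. Each but the last is conditionally binomial with success probability at most $1/2$, and so is odd with probability at most $1/2$. This gives the upper bound.

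Next, $N!S_N/\langle b\rangle^N=\sum_I(-1)^{|I|}(1-2p_I)^N$, where $p_I=\sum_{i\in I}p_i$. Complementary sets give equal terms, and $0\le1-2p_I\le\prod_{i\in I}(1-p_i)$ if $p_I\le1/2$. So the sum is at least $2-2(e^s-1)$, where $s=\sum(1-p_i)^N$. This gives the first lower bound, which is trivial if $s>1$.

Finally, $S_N=\frac{2^{-n}}{(N-n)!}\int_{|t_i|\le b_i}(\sum t_i/2)^{N-n}dt$. The exponent is even, so we may restrict to $t_i\ge b_i-\min(1,b_i)$.
\end{proof}

\begin{lemma}\label{lem:disc}
Let $c$ be large. Consider the surfaces $Z$ with $n$ labelled boundary components and $\chi(Z)=-c$, all of whose components are hyperbolic and have boundary. Then $\sum_ZW_Z\le C^nn^{n/3}A_cS_{3c}$. If $n\le c^{1/10}$, the disconnected $Z$ contribute $O(n^3/c)A_cS_{3c}$. If $n$ is bounded, those without a component of Euler characteristic at most $2-c$ contribute $O(c^{-3})A_cS_{3c}$.
\end{lemma}
\begin{proof}
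Let the components have Euler characteristics $-c_0,\dots,-c_v$, with $c_0$ largest. The product of their polynomials $S_{3c_i}$ is at most $S_{3c}$. From $c/c_0\le2^v$, $c!/c_0!\ge(c/e)^{c-c_0}$ and $s!\le es(s/e)^s$ we get
\[\prod_{i\ge0}A_{c_i}\le A_c\prod_{i\ge1}(c_i/c)^{c_i}.\]
Since $c_i\le c/2$ for $i\ge1$, this and \eqref{eq:W1} prove the last claim.

A component of Euler characteristic $-s$ has at most $s+2$ boundary components. So for $0<t\le1$ the disconnected $Z$ contribute at most $\Theta t^{-n}(e^\eta-1)A_cS_{3c}$, where
\[\eta=\sum_{1\le s\le c/2}(s/c)^s\sum_{l\le s+2}y^l/l!,\qquad y=Ctn.\]
The factor $\Theta$ comes from the largest component. It is at most $C^n$, and it is bounded if $n\le c^{1/10}$, by \eqref{eq:W2}. Suppose $1\le y\le c/100$. The inner sum is at most $3y^2(ey/s)^s$ for $s\le y$, and is always at most $e^y$. Splitting the outer sum at $s=y$ and $s=10y$ gives $\eta=O(y^3/c)$. Take $t=1$ for the second claim. For the first, take $t=n^{-1/3}$ and use $n\le3c$.
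\end{proof}

\subsection{Shear coordinates}\label{sec:shear}
Let $\Sigma$ be a compact surface whose components are hyperbolic and have boundary, with $n$ boundary components in all. A maximal arc system $\sigma$ has $r=-3\chi(\Sigma)$ arcs. Let $\mathbb A(\Sigma)$ be the union of the orthants $\R_{>0}^\sigma$, with Lebesgue measure.

Fix a maximal system $\sigma_0$ and view it as an ideal triangulation. We use the following facts from \cite{FG}. Shear coordinates identify $\R^{\sigma_0}$ with the space of measured laminations whose leaves may spiral to the boundary, and integral points correspond. Outside a countable union of cones of lower dimension, such a lamination is a point of $\mathbb A(\Sigma)$ together with one of $2^n$ choices of spiralling directions. The $i$-th boundary length $b_i$ is the absolute value of the sum of the coordinates over the ends of arcs on the $i$-th boundary component. If a curve $\gamma$ crosses the arcs $a_1,a_2,\dots$ in this cyclic order, then its intersection number with $z\in\R^{\sigma_0}$ is the tropical limit of its trace function:
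\begin{equation}\label{eq:trop}
\iota(z)=\max_s\sum_ts_tz_{a_t}.
\end{equation}
Here $s$ runs over sequences of signs with $s_t\le s_{t+1}$ at left turns and $s_t\ge s_{t+1}$ at right turns.

\begin{lemma}\label{lem:spine}
Let $H$ be a spine of $\Sigma$ whose essential dual arcs belong to $\sigma_0$. If a weighted arc system crosses $H$ with total weight $L$, then its shear coordinates satisfy $\|z\|_1\le4L$, for any spiralling directions.
\end{lemma}
\begin{proof}
Lift one arc, crossing $H$ exactly $m\ge1$ times, to the universal cover. Its ends are joined by a path of at most $m$ edges of the lifted triangulation, and this path contains an endpoint of every edge crossed by the spiralling arc. The arc contributes $\pm1$ to $z$ at the edges where it changes its direction of turning, and nothing elsewhere. The crossed edges containing a given vertex form a fan, and at most two of them are of this kind. So the arc contributes at most $2(m+1)\le4m$.
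\end{proof}

\section{The frequency of multicurves in terms of partitions}\label{sec:exact}
\begin{theorem}\label{thm:exact}
The frequencies of the types of multicurves with $k(\gamma)=K$ add up to $p_d(K)\fb_g$.
\end{theorem}

\subsection{Multicurves with given weights}
An \emph{abstract track} is a finite trivalent graph with one large, one left and one right half-branch at each switch. A multicurve on it is a multiset of primitive closed train paths, up to shift and reversal. An \emph{overlap} is a deck orbit of unordered pairs of lifts to the universal covering tree which meet in a compact segment, counted with the multiplicities of the components. It is \emph{linked} if the two lifts exchange sides along this segment. Let $k(\gamma)$ be the number of linked overlaps.

For a train track in $X$, distinct multicurves on the track are distinct in $X$, and two lifts which diverge in $\widetilde X$ never meet again and have distinct endpoints on that side \cite{PH}. So, as in \cite{CL}, $k(\gamma)$ is the self-intersection number.

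Put $(q)_m=\prod_{i=1}^m(1-q^i)$, and let $w_s$ denote the weight of the large half-branch at a switch $s$.

\begin{prop}\label{prop:track}
Let $w$ be a non-negative integral solution of the switch equations of an abstract track. Summing over the multicurves with weights $w$,
\[\sum_\gamma q^{k(\gamma)}=\frac{\prod_{\text{switches }s}(q)_{w_s}}{\prod_{\text{branches }e}(q)_{w_e}}.\]
\end{prop}
\begin{proof}
Induct on $\sum w_e^2$. Neither side changes if we delete branches of weight $0$, erase bivalent vertices and discard circles. So assume that all weights are positive. A branch $e$ of maximal weight is then large at both ends.

Draw $e$ horizontally, with small half-branches $a_1,a_2$ on the left and $b_1,b_2$ on the right, numbered from the top. Replace $e$ and its two switches by four branches, one joining each $a_i$ to each $b_j$, and by four new switches at which the $a_i$ and $b_j$ are large. Multicurves with weights $w$ correspond bijectively to multicurves on the new track whose new weights $(x_{ij})$ have row sums $w_{a_i}$ and column sums $w_{b_j}$.

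Overlaps correspond as well, with the same sides, except for those whose common segment is exactly $e$. These disappear, and $x_{12}x_{21}$ of them were linked. Since $\sum x_{ij}^2<w_e^2$, the induction hypothesis applies. It remains to check that
\[\sum_{(x_{ij})}q^{x_{12}x_{21}}\frac{(q)_{w_{a_1}}(q)_{w_{a_2}}(q)_{w_{b_1}}(q)_{w_{b_2}}}{\prod(q)_{x_{ij}}}=(q)_{w_e},\]
and this is the $q$-Vandermonde identity.
\end{proof}

For the standard track in a torus the right side is a $q$-binomial coefficient. At $q=1$ this case is an instance of the Gessel--Reutenauer correspondence between words and multisets of primitive necklaces \cite{GR}.

\subsection{Proof of Theorem \ref{thm:exact}}
For $R\ge1$, let $\fm_g^R(K)$ be the total frequency of the multicurves with $k(\gamma)=K$ whose isolated components have weight at most $R$. These form finitely many types. We prove that
\begin{equation}\label{eq:sandwich}
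p_d(K)\,\fm_g^R(0)\le\fm_g^R(K)\le p_d(K)\,\fb_g,
\end{equation}
and the theorem follows by letting $R\to\infty$.

Choose a minimal measured lamination $\lambda_0$ whose complementary regions are ideal triangles. A thin neighborhood of it collapses to a trivalent track $\tau$ with $12g-12$ switches and $18g-18$ branches, on which $\lambda_0$ has positive weights.

Suppose that $\gamma_i/L_i\to\lambda_0$ as currents, with $L_i\to\infty$ and $k(\gamma_i)\le K$. We claim that $\tau$ carries $\gamma_i$ for large $i$. Otherwise a limit of lifts of the $\gamma_i$ is a geodesic which is not a leaf of $\lambda_0$. It must cross $\lambda_0$, and this forces $k(\gamma_i)\to\infty$. Thus, for large $L$, every $\gamma$ with $k(\gamma)\le K$ and $\gamma/L$ in a fixed neighborhood of $\lambda_0$ is carried by $\tau$.

The weight map is continuous and proper on the closed set of currents carried by $\tau$, and it is a homeomorphism onto its image on the laminations among them. Let $U$ be a small ball around the weights of $\lambda_0$. By \eqref{eq:equi}, for each type $\gamma$ with $k(\gamma)\le K$, the average over integral $w\in LU$ of the number of multicurves of that type with weights $w$ tends to $\fc_g(\gamma)/\fb_g$.

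Once all entries of $w$ are at least $K$, the series in Proposition \ref{prop:track} agrees with $(q)_\infty^{-d}$ modulo $q^{K+1}$. So exactly $p_d(K)$ multicurves with $K$ self-intersections have weights $w$. This proves the upper bound in \eqref{eq:sandwich}.

If one of them has an isolated component of weight $m$, then smoothing its crossings along $\tau$ shows that the simple multicurve with weights $w$ has a component of weight at least $m$. This proves the lower bound.\qed

\section{The frequency in terms of blocks}\label{sec:blocks}
\subsection{An integral formula}
A \emph{diagram} $D=(\Sigma,\sigma,\gamma)$ consists of a surface $\Sigma$ as in Section \ref{sec:shear}, a maximal arc system $\sigma$, and a multicurve $\gamma$ all of whose \emph{faces} are discs or annuli. The faces are the complementary components of $\gamma$ in minimal position. Those containing a boundary component of $\Sigma$ are \emph{collars}, and the others are \emph{interior}. We write $\iota_a=\iota(a,\gamma)\ge1$ for $a\in\sigma$. Note that $-\chi(\Sigma)\le k(\gamma)$.

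Let $\gamma\subset X$ be a multicurve with $k(\gamma)<2g-2$. The union of a neighborhood of $\gamma$ with its complementary discs and annuli is canonical up to isotopy. It consists of a surface $\Sigma$ as above and of $j\ge0$ annuli, whose cores have weights $m_1,\dots,m_j$. Its complement $Z$ is non-empty and has hyperbolic components.

\begin{prop}\label{prop:integral}
The total frequency of a family of types with $k(\gamma)<2g-2$ is the sum of
\begin{equation}\label{eq:term}
\frac2{d!\,|\Aut D|\,2^jj!}\int_{\R_{>0}^\sigma\times\R_{>0}^j}e^{-\sum\iota_ax_a-\sum m_ly_l}\,W_Z(b(x),y,y)\,dx\prod_l\frac{dy_l}{y_l}.
\end{equation}
The sum is over the isomorphism classes of diagrams $D$, the integers $j,m_1,\dots,m_j$, and the surfaces $Z$ with boundary components labelled by those of $\Sigma$ and of the annuli, which glue up to a type in the family.
\end{prop}
\begin{proof}
This is the lattice point count of \cite[Sections 3--5]{LRST}, with the annular faces absorbed into $\Sigma$. Cut an integral simple multicurve along the boundary of $Z$. Outside a set of density zero, we obtain a maximal weighted arc system in $\Sigma$, weights $y_l$ across the annuli, and a maximal weighted arc system in $Z$ with matching boundary lengths. Modulo Dehn twists, these can be glued in $\prod b_i\prod y_l$ ways.

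Suppose $Z$ has $v$ components. Its arc systems number $2^{\chi(Z)+v}V_Z$ to leading order if the total length on the boundary of each component is even, and there are none otherwise. The arcs of $\sigma$ and the annuli are the edges of a connected graph on these $v$ components. So the parity conditions define a sublattice of index $2^{v-1}$, and the resulting density is $2W_Z/\prod y_l$. Now apply \eqref{eq:freq} and the orbit--stabilizer formula.
\end{proof}

\begin{remark}
The index $2^{v-1}$, which is present for simple multicurves in \cite{DGZZ}, does not appear in the corresponding formula of \cite{LRST}. It does not affect orders of magnitude, but it matters for the constant in Theorem \ref{thm:fixed}.
\end{remark}

The next lemma is a uniform version of the finite volume theorem of \cite[Section 5]{LRST}.

\begin{lemma}\label{lem:volume}
Fix $(\Sigma,\gamma)$ as in a diagram. Then $\sum_\sigma\prod_{a\in\sigma}\iota_a^{-1}\le16^r$, where $\sigma$ runs over the maximal arc systems modulo Dehn twists in the interior annular faces.
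\end{lemma}
\begin{proof}
Deleting the isolated components only increases the sum, so assume that there are none. Add to the graph $\gamma$ one edge across each interior annulus. The resulting graph contains a spine $H$.

Let $\lambda$ be an integral arc system with $\iota(\lambda,\gamma)\le L$. Its segments in an annular face are disjoint and simple, so after twisting each of them crosses the added edge at most once. Then $\lambda$ crosses $H$ at most $2L$ times. By Lemma \ref{lem:spine} it has shear coordinates of norm at most $8L$. Hence there are at most $(1+o(1))(16L)^r/r!$ twist orbits of such $\lambda$. Each class of $\sigma$ supplies $(1+o(1))L^r/(r!\prod\iota_a)$ of them.
\end{proof}

\subsection{Blocks}
An arc $a\in\sigma$ is a \emph{unit arc} if $\iota_a=1$. Cutting a diagram along its unit arcs gives connected pieces which we call \emph{blocks}. The copies of unit arcs in the boundary of a block are its \emph{legs}, and its other arcs are \emph{inner}. A block $B$ has $2m(B)$ legs, $k(B)$ crossings, $n(B)$ boundary circles, and weight
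\[w_B=\prod_{a\text{ inner}}(\iota_a-1)^{-1}.\]
If $f$ of its faces are interior discs, then
\begin{equation}\label{eq:euler}
\chi(B)=m(B)-k(B)+f.
\end{equation}
The inner arcs cut $B$ into $2(m-\chi)$ hexagons. Therefore $1\le m-\chi\le k$ and $m\le2k$, and there are at most $3k$ inner arcs.

A disc block has at least four legs. The only one with $k=1$ is the \emph{square} $\square$, with two crossing chords and one diagonal. It has $w_\square=1$ and $|\Aut\square|=2$.

A disc block with an interior face has $k\ge3$. If $k=3$, it is a hexagon with three pairwise crossing chords, and we call it a \emph{triangle block}. The short diagonals of the hexagon have $\iota_a=2$ and the long ones have $\iota_a=3$. Two of its $14$ triangulations use no long diagonal, and the others use one. So
\begin{equation}\label{eq:triangle}
\sum_{B\text{ triangle}}\frac{w_B}{|\Aut B|}=\frac{2+12/2}6=\frac43.
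\end{equation}

\begin{lemma}\label{lem:glue}
Any pairing of the legs of a finite multiset $\BB$ of blocks yields a diagram with blocks $\BB$ and with $\sum_{B\in\BB}k(B)$ self-intersections.
\end{lemma}
\begin{proof}
Draw the original multicurves in minimal position with respect to themselves and to the arcs. In the universal cover of the glued surface, the lifted blocks form a tree, and each lifted leg is crossed by one strand, once. So two distinct lifts visit at most one common block. Inside a block, lifts are embedded, meet each other at most once and meet each arc at most once. Thus the glued multicurve is in minimal position, and its components through legs are primitive and distinct.

The faces of a block which touch legs are rectangles, obtained by cutting collars. After gluing they form collars again. The other faces are unchanged.
\end{proof}

From now on we fix $R$, allow only isolated components of weight at most $R$, and let constants depend on $R$.

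\begin{lemma}\label{lem:count}
The weights of the blocks of genus $h$ with $k$ crossings add up to at most $C^k(2h)!$.
\end{lemma}
\begin{proof}
Fix the underlying surface and strands, and glue the legs in some way. Since $(\iota_a-1)^{-1}\le2/\iota_a$, Lemma \ref{lem:volume} bounds the sum over inner arcs by $32^{3k}$.

To count the underlying objects, delete the isolated components, add an edge across each interior annulus and cap off the boundary. This gives a map of genus $h$ with $O(k)$ edges, from which the object can be recovered in at most $C^k$ ways. Such a map arises from a plane tree by adding $2h$ edges to form a one-face map, and then adding non-crossing chords. So there are at most $C^k(4h-1)!!\le C^k(2h)!$ of them.
\end{proof}

\subsection{Random gluings}
Suppose that $\BB$ has $2M\ge2$ legs. There are $(2M-1)!!$ pairings. If no block contains a closed component, then exactly $(2M-2)!!=2^{M-1}(M-1)!$ pairings produce a single curve, and we call these \emph{connected}. The exploration in the next proof is standard; compare \cite{PS}.

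\begin{lemma}\label{lem:pairing}
Choose a uniform pairing, or a uniform connected pairing, and let $n$ be the number of boundary components of the glued surface. For $\xi\ge1$,
\[\E\,\xi^n\le e^{4\xi^2(1+\log M)}\prod_{B\in\BB\text{ not a disc}}\xi^{n(B)}.\]
If all blocks are discs, the expected number of boundary components meeting exactly $\ell$ unit arcs is at most $8\ell^2$.
\end{lemma}
\begin{proof}
Reveal the pairs one at a time, choosing the next free leg adaptively. When $2s$ legs remain, any given partner has probability at most $1/s$. For connected pairings this holds because only the other end of the current strand is forbidden, and all other partners have equally many completions.

Let $\Psi$ count the boundary circles carrying at most one free leg. Initially only non-disc blocks contribute, and at the end $\Psi=n$. Gluing legs on different circles does not increase $\Psi$. Gluing legs on one circle increases it by at most $2$, and only for the at most four partners within distance two. This gives the first bound, since $\prod_{s\le M}(1+4\xi^2/s)\le e^{4\xi^2(1+\log M)}$.

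For the second, mark one of the $2M$ boundary segments between legs, and always glue the next free leg after it. If its boundary component meets exactly $\ell$ unit arcs, then that component closes after $\ell$ steps, so $\Psi$ has increased by then. This has probability at most $4\ell/(M-\ell+1)\le4\ell^2/M$.
\end{proof}

\section{Large genus asymptotics for frequencies}\label{sec:asym}
Put
\[\fs_g=\frac{2A_{2g-2}}{d\cdot d!}\sim\frac{9\sqrt3}{2\pi}\,\frac{g^2}{4^g}\Big(\frac e{3g}\Big)^{4g}.\]

\begin{theorem}\label{thm:total}
If $K=o(g)$, then $\fc_g(\iota=K)\sim p_d(K)\,\fs_g$.
\end{theorem}

We will use the identities
\begin{gather}
\int_{\R_{>0}^\sigma} e^{-\sum\iota_ax_a}\frac{(\sum t_ax_a)^N}{N!}\,dx=[u^N]\prod_a\frac1{\iota_a-t_au},\label{eq:laplace}\\
\frac12\int_0^\infty e^{-my}\Big(2\sinh\frac{yu}2\Big)^2\frac{dy}y=-\frac12\log\Big(1-\frac{u^2}{m^2}\Big).\label{eq:annulus}
\end{gather}
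By \eqref{eq:term}, \eqref{eq:W2} and \eqref{eq:annulus}, the non-separating simple curve has frequency $(1+o(1))\fs_g$. Separating simple curves are negligible \cite{DGZZ}, so the case $K=0$ holds. In the rest of this section $K\ge1$ and $\eps=K/g\to0$.

\subsection{Coefficients}
By \eqref{eq:annulus}, summing over the annuli produces the factor
\[E(u)=\prod_{m=1}^R(1-u^2/m^2)^{-1/2}.\]
Let $\rho=\sqrt{R/(R+1)}$. Consider a function $F=(1-u)^{-\mu}H$, where $H=\prod_{i=1}^s(\iota_i-u)^{-1}$ and all $\iota_i\ge2$. Put $T=\Gamma(\mu)[u^N]F$ if $\mu\ge1$, and $T=H(1)/N$ if $\mu=0$.

\begin{lemma}\label{lem:stable}
Suppose $N\to\infty$ and $\mu+s=o(N)$. Up to uniform factors $1+o(1)$:
\begin{enumerate}
\item increasing $\mu\ge1$ by $1/2$ multiplies $T$ by $\sqrt N$, and passing from $\mu=0$ to $\mu=1$ multiplies it by $N$;
\item decreasing $N$ by $1$ leaves $T$ unchanged;
\item a further factor $(\iota-u)^{-1}$ with $\iota\ge2$ multiplies $T$ by $(\iota-1)^{-1}$;
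\item if $\mu\ge1$, then $[u^N]FE=\rho\,[u^N](1-u)^{-1/2}F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $H=\sum H_iu^i$. The law $H_i/H(1)$ has mean at most $s$, which settles the assertions involving $\mu=0$. For $\mu\ge1$,
\[T=\sum_{i\le N}H_i\frac{\Gamma(N-i+\mu)}{(N-i)!}.\]
The fraction is non-increasing in $i$. So the law proportional to the summands also has mean at most $s$, and it is concentrated on $i=o(N)$. In (1) the $i$-th summand is multiplied by a number which is at most $\sqrt{N+\mu}$, and is asymptotic to $\sqrt N$ for $i=o(N)$. The same reasoning gives (2). For (3), expand $(\iota-u)^{-1}$, and use (2) together with the fact that $F_i=[u^i]F$ is non-decreasing.

For (4), write $[u^N]FE=\sum_te_t(F_{N-t}-F_{N-t-1})$, where $e_t=[u^t]E/(1-u)$. We have $e_t\sim\rho\,[u^t](1-u)^{-3/2}$ as $t\to\infty$. Terms with bounded $t$ contribute $O(F_N)$, whereas $[u^N](1-u)^{-1/2}F$ has order $\sqrt{N/\mu}\,F_N$ by (1).
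\end{proof}

\subsection{The distribution of blocks}
Let $\BB$ be a multiset of blocks with multiplicities $\nu_B$, with $2M$ legs and at most $K$ crossings. Put $|\Aut\BB|=\prod\nu_B!\,|\Aut B|^{\nu_B}$. The quantities
\[c=2g-2+\sum_{B\in\BB}\chi(B)-M,\qquad N=3c\sim d,\qquad F(u)=\prod_{a\in\sigma}\frac1{\iota_a-u}\]
do not depend on the pairing, and $F$ has $\mu=M$. Define
\[\Omega(\BB)=\frac{4A_c\,2^{M-1}\,T}{d!\,|\Aut\BB|}.\]
Then $\Omega(\emptyset)=\fs_g$. Since $A_{c+1}/A_c\sim2d$, applying Lemma \ref{lem:stable} $O(k(B))$ times gives
\begin{equation}\label{eq:add}
(\nu_B+1)\,\Omega(\BB+B)=(1+o(1))^{k(B)}\zeta_B\,\Omega(\BB),\qquad\zeta_B=\frac{w_B(2d)^{\chi(B)}}{|\Aut B|}.
\end{equation}
In particular $\zeta_\square=d$.

Let $\Omega_K$ be the sum of $\Omega(\BB)$ over the multisets with exactly $K$ crossings, and give these multisets the probability $\PP=\Omega/\Omega_K$. Let $B\ne\square$ have $k$ crossings. Exchanging $B$ for $k$ squares, we get from \eqref{eq:add} that
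\begin{equation}\label{eq:switch}
\E\big[\nu_B\,\Phi(\BB-B)\big]=(1+o(1))^k\,\zeta_Bd^{-k}\,\E\big[(\nu_\square)_k\,\Phi(\BB)\big]
\end{equation}
for every non-negative function $\Phi$ of the non-square blocks.

Put $\theta_B=\zeta_B(2K/d)^{k(B)}$. Iterating \eqref{eq:switch} bounds the joint factorial moments of the $\nu_B$, $B\ne\square$, by those of independent Poisson variables with means $\theta_B$.

A block of genus $h$ has $\chi(B)=2-2h-n(B)$ and $2h\le K+1$. So Lemma \ref{lem:count} gives, for fixed $k_0$ and $1\le\xi\le d$,
\begin{equation}\label{eq:theta}
\sum_{\substack{B\text{ disc}\\k(B)\ge k_0}}k(B)\theta_B=O(g\eps^{k_0}),\qquad
\sum_{B\text{ not a disc}}k(B)\theta_B\,\xi^{n(B)}=O(\eps\xi^2),\qquad
\sum_{\chi(B)<0}\theta_B=O(\eps/g).
\end{equation}
Consequently:
\begin{itemize}
\item all blocks are discs with probability $1-O(\eps)$;
\item $\E(K-\nu_\square)=O(\eps K)$;
\item $\PP(M=0)=O(\eps/g)$, since a block without legs has $\chi<0$;
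\item the product in Lemma \ref{lem:pairing} has expectation at most $e^{C\xi^2}$.
\end{itemize}

\begin{prop}\label{prop:compare}
Uniformly over multisets $\BB$ of discs with $K$ crossings, the terms of $\fc_g(\iota=K)$ with blocks $\BB$ and connected $Z$ add up to $(1+o(1))\Omega(\BB)$. All remaining terms add up to $o(\Omega_K)$. The same holds for $\fm_g^R(K)$, with $\Omega$ multiplied by $\kappa=2\rho\sqrt{d/\pi}$.
\end{prop}
\begin{proof}
\emph{Ideal weights.} In \eqref{eq:term}, replace $\sum_ZW_Z$ by $A_cS_N$. Then replace the coefficients of the hyperbolic sines belonging to $\partial\Sigma$ by the upper bound of Lemma \ref{lem:sinh}. Call the result the \emph{ideal weight}. Since $\langle b(x)\rangle=\sum x_a$, formula \eqref{eq:laplace} shows that the ideal weight of a diagram is $\frac{4A_c}{d!\,|\Aut D|}[u^N]F$ for curves. For multicurves, after summing over annuli, $F$ is replaced by $FE$.

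Now sum over pairings, using Lemma \ref{lem:glue}. If $M\ge1$, the ideal weight of $\BB$ for curves is $\Omega(\BB)$, or $0$ if some block contains a closed component. For multicurves it is $(1+o(1))\kappa\Omega(\BB)$, by Lemma \ref{lem:stable} and the identity $(2M-1)!!=2^M\Gamma(M+\frac12)/\sqrt\pi$. If $M=0$, both ideal weights are $O(d\,\Omega(\BB))$. Hence the multisets containing a non-disc have total ideal weight $o(\Omega_K)$ for curves and $o(\kappa\Omega_K)$ for multicurves.

\emph{Many boundary components.} Let $n=|\partial Z|\le6g$. Multiplying the ideal weights by $\xi^n$ replaces $E$ by $E^{\xi^2}$. The first $N+1$ coefficients of this series add up to at most $4E(1-1/N)^{\xi^2}\le e^{C\xi^2\log g}$. By Lemma \ref{lem:pairing}, the total is then at most $e^{C\xi^2\log g}\Omega_K$ for $1\le\xi\le d$.

For $n\ge g^{1/20}$ take $\xi^2=n/\log g$. The ideal weight of the terms with this $n$ is at most $(C\log g/n)^{n/2}\Omega_K$. By Lemma \ref{lem:disc}, their true weight is larger by a factor of at most $C^nn^{n/3}$. Both are negligible after summing over $n$. For a single multiset of discs, the same bounds hold relative to $\Omega(\BB)$.

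For $n<g^{1/20}$, Lemma \ref{lem:disc} and \eqref{eq:W2} show that disconnected $Z$ are negligible, and that $W_Z=(1+o(1))A_cS_N$ for connected $Z$. This proves all the upper bounds.

\emph{The lower bound.} Let all blocks be discs, so that $M\ge2$. We must control the error terms in the first inequality of Lemma \ref{lem:sinh}. Suppose the $i$-th boundary component meets $\ell\ge1$ unit arcs. Then $\langle b\rangle-b_i/2\le\sum t_ax_a$, where $t_a=1/2$ on $\lceil\ell/2\rceil\le M-1$ of these arcs and $t_a=1$ elsewhere. In \eqref{eq:laplace}, this replaces $\lceil\ell/2\rceil$ factors $1/(1-u)$ by $2/(2-u)$. By Lemma \ref{lem:stable}, each replacement multiplies the coefficient by $O(M/N)=O(\eps)$, with or without the factor $E$. By Lemma \ref{lem:pairing}, the relative error averaged over pairings is $O(\sum_\ell\ell^2(C\eps)^{\ell/2})=o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:total}}
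Proposition \ref{prop:compare} gives $\fc_g(\iota=K)\sim\Omega_K$ and $\fm_g^R(K)\sim\kappa\Omega_K$. By \cite[Theorem 1.2]{DGZZ2}, $\fm_g^R(0)/\fb_g\to\rho$. Insert these in \eqref{eq:sandwich}, and let first $g$ and then $R$ tend to infinity. We obtain
\[\fc_g(\iota=K)\sim\tfrac12\sqrt{\pi/d}\;p_d(K)\,\fb_g.\]
For $K=1$ we have $p_d(1)=d$ and $\Omega_1\sim\Omega(\square)\sim d\,\fs_g$. Hence $\frac12\sqrt{\pi/d}\,\fb_g\sim\fs_g$, and the theorem follows.\qed

\section{Separating curves}\label{sec:sep}
\subsection{Fixed self-intersection number}
\begin{theorem}\label{thm:fixed}
For fixed $K\ge1$,
\[\frac{\fc_g(\iota=K,\sep)}{\fc_g(\iota=K,\ns)}\sim\frac{\frac83(K)_3+3(K)_2+K}{d^2}\sim\frac{K(8K^2-15K+10)}{108\,g^2}.\]
\end{theorem}
\begin{proof}
It suffices to prove this with denominator $\fc_g(\iota=K)\sim\fs_gd^K/K!$. There are finitely many pairs $(\Sigma,\gamma)$. By Lemma \ref{lem:disc}, up to a relative error $O(g^{-3})$ we may assume that $Z$ is the union of one large component and a possibly empty surface $Z'$ with $e=-\chi(Z')\le2$. Let $I=\partial Z'$. By \eqref{eq:W2}, the term \eqref{eq:term} is $1+o(1)$ times
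\begin{equation}\label{eq:signs}
\frac{2A_{c-e}}{d!\,|\Aut D|}\,[u^{3(c-e)}]\sum_{(s_i)}\prod_{i\notin I}s_i\int e^{-\sum\iota_ax_a+\frac u2\sum_{i\notin I}s_ib_i}\,W_{Z'}(b_I)\,dx,
\end{equation}
where the signs $s_i=\pm1$ are indexed by the boundary components outside $I$.

Let $M'$ be the number of unit arcs with no end on $I$. Each of them contributes a factor $1$ or $1/(1\pm u)$ to the integral. Since $W_{Z'}(b_I)\le Ce^{\sum_Ib_i/8}$, the remaining factor is holomorphic and $O(\prod\iota_a^{-1})$ on $|u|\le5/4$. So the term is $O(\fs_gg^{K-\Delta}\prod\iota_a^{-1})$, where
\[\Delta=\sum_{B\in\BB}\big(k(B)-\chi(B)\big)+e+(M-M'),\]
and it is exponentially smaller if $M'=0$. Lemma \ref{lem:volume} allows us to sum over $\sigma$ and to pass to the limit term by term. We must therefore list the separating terms with $\Delta\le2$ and $M'\ge1$. In these, every block has legs and none contains a closed component. Note that $k(B)-\chi(B)\ge0$, with equality only for squares.

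If $e=0$, some block has an interior face. By \eqref{eq:euler} there are three possibilities for it, each with $k-\chi=2$:
\begin{enumerate}
\item[(i)] a triangle block;
\item[(ii)] an annulus with one strand attached to each boundary circle, each strand having one self-crossing and the two being disjoint;
\item[(iii)] an annulus with a single strand, which has two self-crossings.
\end{enumerate}
Suppose $e\ge1$. If all blocks are squares, then $e=M-M'=1$. In this case $|I|$ is odd and at most $2$, so $I$ is a single boundary component, made by gluing adjacent legs of a square. Otherwise $e=1$, $M=M'$, and $I$ is the legless boundary circle of an annular block with one crossing. Both cases give:
\begin{enumerate}
\item[(iv)] an annulus with a single strand, which has one self-crossing, with a one-holed torus attached to the other boundary circle.
\end{enumerate}

Thus $\Delta=2$ in all cases. Cutting $\Sigma\cup Z'$ along the $M'$ arcs leaves $K-k$ squares and one piece from the list, with $k$ crossings and Euler characteristic $\chi=k-2$. A pole of order $M'$ in \eqref{eq:signs} requires equal signs at all ends of these $M'$ arcs, and the poles at $1$ and $-1$ contribute equally.

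Take these signs positive and $u=1$. Let $\omega$ be the factor belonging to the inner arcs of the piece, summed over any remaining sign and over its arc systems, each divided by the order of its automorphism group. Summing over the $2^{M'-1}(M'-1)!$ connected pairings, the contribution is asymptotic to
\[\fs_g\,\omega\,(2d)^\chi\frac{d^{K-k}}{(K-k)!}=\frac{\fs_gd^K}{K!}\cdot\frac{2^\chi\omega\,(K)_k}{d^2}.\]

It remains to compute $\omega$. In case (i), $\omega=4/3$ by \eqref{eq:triangle}.

In the other cases, a boundary circle with two legs has two segments $P,Q$ between them. Suppose its strand has $k'$ self-crossings. With suitable labelling, an arc across the annulus meets this strand $k'+1$ times if it starts at $P$, and $k'$ times if it starts at $Q$. A loop around the annulus based at $P$ or $Q$ meets it twice, and so contributes the factor $1$.

In case (ii), arcs across the annulus of the kinds $PP'$, $PQ'$, $QP'$, $QQ'$ contribute $\frac13,\frac12,\frac12,1$. Modulo twisting there are six systems without a loop, eight with one loop and four with two. Their total weights are, respectively,
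\[\tfrac2{12}+\big(\tfrac1{36}+\tfrac2{12}+\tfrac14\big)=\tfrac{22}{36},\qquad
2\big(\tfrac1{18}+\tfrac1{12}+\tfrac14+\tfrac12\big)=\tfrac{64}{36},\qquad
\tfrac19+\tfrac24+1=\tfrac{58}{36}.\]
These add up to $4$. Dividing by the symmetry exchanging the two circles gives $\omega=2$.

In cases (iii) and (iv) there are three systems: both arcs across the annulus, or one of them together with the loop at its base. If the two arcs contribute $\alpha_P$ and $\alpha_Q$, the total is $\alpha_P\alpha_Q+\alpha_P+\alpha_Q$. In (iii), the two signs on the legless circle give $(\alpha_P,\alpha_Q)=(\frac12,1)$ and $(\frac13,\frac12)$, so $\omega=2-1=1$.

In (iv), insert $e^{-tb}$, where $b$ is the length of the legless circle. Then $\alpha_P=1/(\frac32+t)$ and $\alpha_Q=1/(\frac12+t)$. The total is $2/(\frac12+t)$, the Laplace transform of $2e^{-b/2}$. Hence $\omega=\int_0^\infty2e^{-b/2}\frac{b^3}{96}\,db=2$.

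The four values of $2^\chi\omega(K)_k$ are therefore $\frac83(K)_3$, $2(K)_2$, $(K)_2$ and $K$.
\end{proof}

\begin{remark}
A non-separating curve $\gamma$ with ribbon graph $G$ has $2^K$ arc systems with $\Delta=0$. So \eqref{eq:signs} also gives, for fixed $K\ge1$,
\[\fc_g(\gamma)\sim\frac{2\,(6g)^K}{(2K-1)!\,|\Aut G|}\,\fs_g.\]
This answers the question in \cite{LRST} of how the constant depends on $G$.
\end{remark}

\subsection{The threshold}
\begin{theorem}\label{thm:threshold}
Uniformly in $K\ge0$, the proportion of non-separating curves is $e^{-2K^3/27g^2}+o(1)$. If $K/g^{2/3}\to t<\infty$, then with probability tending to $1$ all complementary components but one are triangles, and their number converges in law to a Poisson variable of mean $2t^3/27$.
\end{theorem}
\begin{proof}
It suffices to argue along subsequences. The case $K=0$ is in \cite{DGZZ}. If $K\ge2g$, the complement has Euler characteristic at least $2$ and is disconnected. The case $\delta g\le K<2g$ is Proposition \ref{prop:linear} below.

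So let $1\le K=o(g)$. By Proposition \ref{prop:compare} we may assume that $Z$ is connected and that the blocks are discs distributed according to $\PP$. The complementary components other than the one containing $Z$ are then the interior faces of the blocks. Let $Y$ count the triangle blocks. By \eqref{eq:triangle} and \eqref{eq:switch},
\begin{equation}\label{eq:poisson}
(i+1)\,\PP(Y=i+1)=(1+o(1))\frac8{3d^2}\,\E\big[(\nu_\square)_3\,\mathbf 1_{Y=i}\big].
\end{equation}
Recall that $\nu_\square/K\to1$ in probability.

If $K^3/g^2\to\infty$, then \eqref{eq:poisson} with $i=0$ gives $\PP(Y=0)\to0$. If $K/g^{2/3}\to t<\infty$, then $\E Y$ is bounded, and the right side of \eqref{eq:poisson} is $\frac{2t^3}{27}\PP(Y=i)+o(1)$. So $Y$ converges to the stated Poisson law. Any other disc block with an interior face has at least four crossings. By \eqref{eq:theta} the expected number of these is $O(K^4/g^3)=o(1)$.
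\end{proof}

\subsection{Self-intersection number of the order of the genus}
\begin{prop}\label{prop:linear}
Fix $\delta>0$. Uniformly for $\delta g\le K<2g$, we have $\fc_g(\iota=K,\ns)=o(\fc_g(\iota=K))$.
\end{prop}

Constants now depend on $\delta$. Put
\[J=\lfloor g/\sqrt{\log g}\rfloor,\quad K_0=\min(K,2g-2),\quad c_0=2g-2-K_0,\quad c=2g-2-K+J,\quad N=3c.\]
Let $\G$ be the set of connected pairings of $K_0$ numbered squares with numbered legs. Define $\G'$ in the same way for $K-3J$ squares and $J$ copies of one triangle block. Each element $G$ of $\G$ or $\G'$ gives a diagram $(\Sigma,\sigma_0,\gamma)$.

The only arcs of $\Sigma$ meeting $\gamma$ once are the glued legs, because such an arc is dual to an edge with collars on both sides. So a pair $(\Sigma,\gamma)$ from $\G$ occurs $4^{K_0}K_0!/|\Aut(\Sigma,\gamma)|$ times, and similarly for $\G'$.

In shear coordinates for $\sigma_0$, put $S(z)=\sum z_a$. Then $|S|\le\langle b\rangle\le\iota$, and $|S|=\langle b\rangle$ on one of the $2^n$ copies of $\mathbb A(\Sigma)$. With the convention $A_0=1$, define
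\begin{gather*}
I_p(G)=\int_{\R^{\sigma_0}}e^{-\iota(z)}\frac{|S(z)|^p}{p!}\,dz,\qquad Q=\frac{A_{c_0}}{d!\,4^{K_0}K_0!}\sum_{G\in\G}I_{3c_0}(G),\\
Q'=\frac{A_c}{d!\,4^{K-3J}(K-3J)!\,6^JJ!}\sum_{G\in\G'}I_N(G).
\end{gather*}
Let $\PP_p$ be the probability measure proportional to the integrand of $I_p$. By homogeneity, $\E_p\iota=r+p$. The proposition follows at once from the next two lemmas.

\begin{lemma}
We have $\fc_g(\iota=K,\ns)\le e^{o(J)}Q$ and $\fc_g(\iota=K)\ge e^{-o(J)}Q'$.
\end{lemma}
\begin{proof}
For $p\le6g$ we have $C^{-g}\le I_p(G)\le C^g$. The lower bound comes from the cube $[1,2]^r$. The upper bound follows from $I_p\le\binom{r+p-1}pI_0$ and Lemma \ref{lem:volume}.

Let $n_0=g/(\log g)^{3/4}$. By Lemma \ref{lem:pairing} with $\xi=g^{1/3}$, the pairings with $n>n_0$ form a superexponentially small proportion, even when counted with weight $C^n$. We may thus restrict both sums to $n\le n_0$.

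If $K\le2g-3$, the first inequality now follows from \eqref{eq:term}, \eqref{eq:W1} and Lemma \ref{lem:sinh}.

If $K=2g-2$, the complement of a non-separating $\gamma$ is an annulus with core $\beta$, and we put $\gamma^-=\gamma$. If $K=2g-1$, the complement is a disc, and we smooth one crossing so as to keep a single curve $\gamma^-$. Its complement is again an annulus with core $\beta$, and $\iota(\cdot,\gamma^-)\le\iota(\cdot,\gamma)$. Each type of $\gamma^-$ arises from $O(g^2)$ types of $\gamma$.

Cutting an integral $\lambda$ with $\iota(\lambda,\gamma)\le L$ along $\beta$ gives an arc system with $b_1=b_2\le L$. We claim that each arc system comes from $O(L)$ such $\lambda$, modulo $\Stab(\gamma)$. For $K=2g-2$ there are only $b_1$ gluings modulo twists. For $K=2g-1$, the graph $\gamma$ contains a simple loop $\eta$ crossing $\beta$ essentially, and $\iota(\lambda,\eta)\le L$. The claim then follows from the inequality
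\[\iota(T_\beta^m\lambda,\eta)+\iota(\lambda,\eta)\ge(|m|-2)\,\iota(\lambda,\beta)\,\iota(\beta,\eta)\]
for the Dehn twist $T_\beta$; see \cite{Iv}.

So $\fc_g(\gamma)$ is at most $C$ times the lattice volume of the hyperplane section $\{b_1=b_2,\ \iota\le1\}$, for the ribbon graph $G$ of $\gamma^-$. Thicken this section by $1/g$ along a transverse coordinate. Since $\iota$ is $C$-Lipschitz in each coordinate, its volume is at most $Cg\,I_0(G)/d!$. Polynomial factors are $e^{o(J)}$, so the first inequality holds in these cases too.

For the second inequality, attach a connected $Z$ to $G\in\G'$ with $n\le n_0$. Since $c\ge J-1$, the estimate \eqref{eq:W3} applies. Under $\PP_N$, each of the following events has probability at least $0.9$:
\[\langle b\rangle\le Cg,\qquad|S|\ge N/C,\qquad\prod_i\min(1,b_i)\ge C^{-n}.\]
The first follows from $\E_N\iota=d$. For the second, translating one coordinate by $N$ increases the density by a large factor on $\{|S|<N/C\}$. For the third, moving a coordinate by at most $1$ in the direction which increases $|S|$ lowers the density by at most a constant factor. So every $b_i$ has bounded density, and Markov's inequality applies to $-\sum\log\min(1,b_i)$.

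On the intersection of these events, the last bound of Lemma \ref{lem:sinh} gives
\[W_Z(b)\ge\Big(\frac N{Cg}\Big)^nA_c\frac{\langle b\rangle^N}{N!}\ge e^{-o(J)}A_c\frac{|S|^N}{N!},\]
because $n\log(Cg/N)=O(n_0\log\log g)=o(J)$. Insert this in \eqref{eq:term}.
\end{proof}

\begin{lemma}
We have $Q'\ge(g/CJ)^JQ$.
\end{lemma}
\begin{proof}
We write the proof for $K\le2g-2$. For $K=2g-1$, one square fewer is removed below, which changes only polynomial factors.

\emph{Step 1: raising the exponent.} Fix $G\in\G$. Lemma \ref{lem:spine}, applied to the spine $\gamma$, gives $\|z\|_1\le4\iota(z)$. In a square each strand turns once left and once right. Hence in \eqref{eq:trop} the signs on the unit arcs can be chosen freely, and changing one of them requires adjusting only the two neighboring signs, which lie on diagonals.

Let $y,y'$ be the coordinates of the diagonals next to a unit arc $a$. Call $a$ \emph{active} if $z_a>|y|+|y'|$. As a function of $z_a$ alone, $\iota$ is a constant plus $|z_a-t|$, with $|t|\le|y|+|y'|$. So under $\PP_0$, given the other coordinates, $a$ is active with probability at least $\frac12e^{-2(|y|+|y'|)}$. Since $\E_0\|z\|_1\le Cg$, Jensen's inequality shows that the expected number of active arcs is at least $g/C$. Therefore at least $g/C$ arcs are active with probability at least $1/C$.

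Condition on the set of active arcs and on all other coordinates. The excesses $z_a-|y|-|y'|$ are then independent standard exponential variables. So $S$ is a constant plus a Gamma variable $\Gamma$, whose shape $m$ is the number of active arcs. The difference of two independent copies of $\Gamma$ has the law of $\sqrt{2\Gamma}$ times an independent standard normal variable. Its $L^N$-norm is thus at least $\sqrt{mN}/C$. It follows that
\begin{equation}\label{eq:moment}
(\E_0|S|^N)^{1/N}\ge\sqrt{Ng}/C.
\end{equation}
Moments are log-convex and $N-3c_0=3J$, so
\begin{equation}\label{eq:raise}
I_N(G)\ge\big(g/CN\big)^{3J/2}I_{3c_0}(G).
\end{equation}

\emph{Step 2: inserting triangles.} A connected pairing is a cyclic word in the oriented chords of the blocks, up to reversal. Delete the $6J$ chords of the last $3J$ squares. Put the $3J$ chords of the triangle blocks, in a fixed order, in the places of the first chords of these squares. This defines a map $G\mapsto G'$ from $\G$ to $\G'$ whose fibers have size at most $(Cg)^{3J}$.

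Call a coordinate \emph{local} if it belongs to a leg or diagonal of a removed square, or to the diagonal of an adjacent square. We have $\E_N\|z\|_1\le Cg$. So for at least half of the renumberings of the squares of $G$, the local coordinates have expected $\ell^1$-norm at most $CJ$. Fix such a numbering. By Markov's inequality and \eqref{eq:moment}, with $\PP_N$-probability at least $1/2$ the local norm is at most $CJ$ and $|S|\ge\sqrt{Ng}/C$.

For such a point $z$, define points $z'$ for $G'$ by keeping the coordinates of the arcs common to $G$ and $G'$, and choosing the new coordinates arbitrarily in $[0,1]$. An admissible sign sequence for $G'$ becomes one for $G$ after changes on local and new arcs only. Therefore $\iota(z')\le\iota(z)+CJ$. Also $|S(z')|\ge|S(z)|-CJ$, and since $J=o(\sqrt{Ng})$ and $N\le Cg$, this gives $|S(z')|^N\ge C^{-J}|S(z)|^N$.

The forgotten coordinates range over an $\ell^1$-ball of radius $CJ$, which has volume at most $C^J$. Thus $I_N(G')\ge C^{-J}I_N(G)$. As $I_N(G)$ does not depend on the numbering,
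\[\sum_{\G'}I_N\ge(Cg)^{-3J}\sum_{\G}I_N.\]

\emph{Step 3.} We have $A_c/A_{c_0}\ge(N/C)^J$ and $K!/((K-3J)!\,J!)\ge(g^3/CJ)^J$. Together with \eqref{eq:raise} and Step 2, these give
\[\frac{Q'}Q\ge\Big(\frac N{CJ}\Big)^J\Big(\frac gN\Big)^{3J/2}\ge\Big(\frac g{CJ}\Big)^J,\]
where the last step uses $N\le Cg$.
\end{proof}

\end{document}
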